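\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title[Hamiltonian diffeomorphisms with global dominated splitting]
{A Hamiltonian diffeomorphism can have a global dominated splitting}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $M$ be a closed symplectic manifold whose tangent bundle
contains a trivial symplectic subbundle of rank $44$, for example
the standard torus $\T^{2n}$ with $n\ge22$. We show that partially
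hyperbolic maps are dense among the Hamiltonian diffeomorphisms of
$M$, both in the $C^0$ topology and in the Hofer metric. This gives
$C^1$ open sets of Hamiltonian diffeomorphisms without elliptic
periodic points, and robustly transitive Hamiltonian diffeomorphisms
of simply connected K\"ahler manifolds. The proof uses convex
integration and a cone criterion.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Z} Zhang proved that no minimal diffeomorphism has a global
dominated splitting. This is one answer to a general question: which
properties of a system rule out such a splitting? Other answers are
topological. For instance, Burago and Ivanov \cite{BI} showed that
there is no partially hyperbolic diffeomorphism on $S^3$, and none
isotopic to the identity on $\T^3$.

For symplectic maps the question is of special interest. There a
global dominated splitting implies partial hyperbolicity (see
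\cite{BV}), and this property separates two kinds of typical
dynamics. A $C^1$ generic symplectomorphism that is not partially
hyperbolic has dense elliptic periodic points, and a robustly
transitive one must be partially hyperbolic \cite{HT,SX}. A $C^1$
generic partially hyperbolic one is ergodic \cite{ABW}. So one would
like to know whether the second kind ever occurs for a time-periodic
Hamiltonian on a closed manifold. The familiar examples do not help.
Toral automorphisms are not isotopic to the identity, and the time-one
maps of their suspensions, multiplied by a circle, have nonzero flux. To our knowledge no
Hamiltonian diffeomorphism of a closed manifold was known to have a
global dominated splitting. In this paper we show that they exist,
and that on many manifolds they are dense.

All maps are $C^\infty$ unless stated otherwise. An invariant
splitting $TM=E\oplus F$ of a diffeomorphism $f$ is {\it dominated} if
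for some $k\ge1$
\[
\|Df^k|_{E(x)}\|\cdot\|Df^{-k}|_{F(f^kx)}\|\le1/2\quad\text{for all }x\in M.
\]
The map $f$ is {\it partially hyperbolic} if it has an invariant
splitting $E^s\oplus E^c\oplus E^u$ such that $E^s\ne0$ is uniformly
contracted, $E^u\ne0$ is uniformly expanded, and both
$E^s\oplus(E^c\oplus E^u)$ and $(E^s\oplus E^c)\oplus E^u$ are
dominated. This is a $C^1$ open condition.

Let $(M,\omega)$ be a closed symplectic manifold. The Hamiltonian
vector field of $K$ is defined by $\omega(X_K,\cdot)=dK$. The group
$\Ham(M)$ consists of the time-one maps of time-dependent
Hamiltonians $K_t$, and the {\it Hofer norm} of such a map is the
infimum of $\int_0^1(\max K_t-\min K_t)\,dt$. A {\it frame of rank
$2k$} is a bundle map $M\times\R^{2k}\to TM$ that is symplectic on
each fiber. It exists if and only if $M$ has $k$ vector fields that
are everywhere independent over $\mathbb{C}$, for a compatible almost
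complex structure. We can now state our result.

\vskip.4cm

\noindent{\bf Main Theorem.} {\it Let $(M,\omega)$ be a closed
symplectic manifold with a frame $e$ of rank $44$. Let $g$ be a
symplectomorphism such that $g_*e$ is homotopic to $e$ through
frames. Then for every $\epsilon>0$ there is $h\in\Ham(M)$, with
$d_{C^0}(h,\mathrm{id})<\epsilon$ and Hofer norm less than
$\epsilon$, such that $g\circ h$ is partially hyperbolic with
$\dim E^s=\dim E^u=1$.}

\vskip.4cm

The condition on $g$ holds for every $g\in\Ham(M)$. The condition on
$M$ holds for $\T^{2n}$ with $n\ge22$, and for the product of
$\T^{44}$ with any closed symplectic manifold. For a simply connected
example, let $Q$ be a smooth intersection of two quadrics in
$\mathbb{CP}^5$. Its total Chern class is $(1+x)^6(1+2x)^{-2}$, so
$\chi(Q)=0$ and $Q$ has a nowhere vanishing vector field. Hence the
K\"ahler manifold $Q^{22}$ has a frame of rank $44$.

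\begin{cor}\label{cor}
Let $M$ be a closed connected symplectic manifold with a frame of
rank $44$. There is a $C^1$ open set $\mathcal{U}\subset\Ham(M)$,
dense in the $C^0$ topology and in the Hofer metric, with the
following properties.
\begin{enumerate}
\item Each $f\in\mathcal{U}$ has positive entropy with respect to
volume, and has no periodic point with all eigenvalues on the unit
circle.
\item If $H^1(M;\R)=0$, each $f\in\mathcal{U}$ has a neighborhood in
the space of $C^1$ symplectomorphisms in which every map is
transitive and the generic map is ergodic.
\end{enumerate}
\end{cor}

There are two earlier constructions close to ours, neither of them
symplectic. Gogolev, Ontaneda and Rodriguez Hertz \cite{GOR} found
the first partially hyperbolic diffeomorphisms of simply connected
manifolds, using torus bundles over maps that act nontrivially on
cohomology. Bonatti, Gogolev, Hammerlindl and Potrie \cite{BGHP}
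produced new partially hyperbolic maps from old ones, by composing
high iterates with diffeomorphisms that put the bundles in transverse
position. We borrow this scheme, but we have no hyperbolic map to
start with. Its role is played by the identity, read in two very
different moving frames. The hyperplane fields involved are not
integrable, as in the Borel--Smale example discussed in \cite{W}. The
main work is to achieve transversality by a Hamiltonian
diffeomorphism. We reduce this to a differential inequality, and
solve it with fast oscillations in the manner of Nash and Gromov
\cite{G}.

\section{phases and fast oscillations}

This section contains two elementary tools. We write
$\T=\R/2\pi\mathbb{Z}$, and $S_m$ for the unit sphere of
$\mathbb{C}^m$ with the Hopf flow $w\mapsto e^{i\theta}w$. A $1$-form
$\xi$ usually has no primitive. The first tool is a substitute for
the function $e^{iN\int\xi}$, with values in a sphere.

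\begin{pro}\label{phase}
Let $\xi$ be a $1$-form on a closed manifold $Y$, and let $m>\dim Y$.
There are maps $\Theta_N:Y\to S_m$ such that, in every chart,
\begin{equation}\label{ph}
\Theta_N(y+v/N)-e^{i\xi_y(v)}\Theta_N(y)\to0\quad\text{as }N\to\infty,
\end{equation}
together with all derivatives in $v$, uniformly for $(y,v)$ in
compact sets. In particular $N^{-1}d\Theta_N-i\Theta_N\xi\to0$
uniformly.
\end{pro}

We call $\Theta_N$ a {\it phase} for $\xi$.

\begin{proof}
Fix $\eta>0$. A fine triangulation gives functions
$\chi_1,\dots,\chi_m$ with $\sum\chi_l^2=1$, each supported in a
disjoint union of small sets. If these sets are small enough, there
are functions $c_l$ with $|dc_l-\xi|<\eta$ on the support of
$\chi_l$. Put $\Theta_N=(\chi_le^{iNc_l})_{l\le m}$. As $N\to\infty$,
the $l$-th coordinate of $\Theta_N(y+v/N)$ differs from
$e^{i\,dc_l(y)v}\chi_l(y)e^{iNc_l(y)}$ by a term tending to zero with
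all its $v$-derivatives. So the upper limit of any given $C^r$ norm in
\eqref{ph} is $O(\eta)$. Now let $\eta$ tend to zero slowly enough as
$N\to\infty$.
\end{proof}

The second tool produces functions with a prescribed oscillating
differential.

\begin{pro}\label{osc}
Let $Y,Z$ be closed manifolds and $\xi$ be a $1$-form on $Y$. Let
$P:Z\times Y\times\T\to\R^d$ have zero mean in the last variable. For
every $\epsilon>0$ there are maps $\vartheta:Y\to\T$ and
$G:Z\times Y\to\R^d$ with
\[
|d_yG-P(z,y,\vartheta(y))\,\xi|<\epsilon,\qquad |G|+|d_zG|<\epsilon.
\]
\end{pro}

\begin{proof}
Take $m>\dim Y$ and put $\psi(w)=\sum_{l=1}^m\mathrm{Re}(w_l^l)$ on
$S_m$. The restrictions of $\psi$ to the Hopf circles form a compact
family of nonconstant trigonometric polynomials. By van der Corput's
lemma, the means of $e^{iq\psi}$ over these circles tend to zero
uniformly as $|q|\to\infty$. Expand $P$ in a Fourier series in its
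last variable. It follows that the mean $\bar P(z,y,w)$ of
$P(z,y,q\psi(\cdot))$ over the circle through $w$ is uniformly small
for large $q$. Fix $q$ with $|\bar P\xi|<\epsilon/2$.

There is a smooth function $\Gamma(z,y,w)$ whose derivative along the
Hopf flow is $P(z,y,q\psi(w))-\bar P(z,y,w)$. Let $\Theta_N$ be a
phase for $\xi$. For large $N$ we can take
$\vartheta=q\psi\circ\Theta_N$ and $G=N^{-1}\Gamma(z,y,\Theta_N(y))$.
\end{proof}

\section{transversality by Hamiltonian diffeomorphisms}

We first solve a differential inequality, in which no symplectic
structure appears. For a function $G(x,y)$ on $Y_1\times Y_2$, the
mixed second derivative $d_xd_yG$ is a well defined bilinear form on
$T_xY_1\times T_yY_2$. It cannot be everywhere positive on a fixed
pair of vector fields $u(x),s(y)$. It can if $u$ is allowed to depend
on $y$, and $s$ on $x$.

\begin{pro}\label{ineq}
Let $u_r$ and $s_r$, $r\in\R$, be smooth families of vector fields on
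closed manifolds $Y_1$ and $Y_2$ respectively. Assume that $u_0$ and
$\partial_ru_r|_{r=0}$ are everywhere linearly independent, and
likewise for $s$. Then there are real functions
\[
H(\phi,y),\quad H'(\psi,x),\quad G(\phi,\psi,x,y)
\qquad(\phi,\psi\in\T,\ x\in Y_1,\ y\in Y_2)
\]
such that $H$ has zero mean in $\phi$, $H'$ has zero mean in $\psi$,
and everywhere
\begin{equation}\label{pos}
d_xd_yG\big(u_{H(\phi,y)}(x),\,s_{H'(\psi,x)}(y)\big)>0.
\end{equation}
\end{pro}

\begin{proof}
Only small values of $r$ will be used. Choose $1$-forms $\mu,\nu$ on
$Y_1$ with $\mu(u_0)=1$, $\nu(u_0)=0$ and
$\nu(\partial_ru_r|_{r=0})=1$. Dividing $u_r$ by the positive function
$\mu(u_r)$ does not affect \eqref{pos}. After doing the same on
$Y_2$, we may assume that for small $r$
\[
\mu(u_r)=\mu'(s_r)=1,\qquad \nu(u_r)=U(x,r),\qquad \nu'(s_r)=V(y,r),
\]
where $U$ and $V$ are smooth and equal to $r+O(r^2)$.

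\medskip

Step 1. {\it The profile of $H$.} Let
$(\rho_1,\dots,\rho_4)=(-2,-1,1,2)$ and fix four disjoint closed arcs
$I_j\subset\T$. For $c\in\R^4$ put $\ell_c(r)=\sum_jc_j(r-\rho_j)$.
Call a pair $(c,R)$, where $R:\T\to\R$, {\it admissible} if
\[
\ell_c\circ R>0,\quad\text{and}\quad R=\rho_j\text{ on }I_j
\text{ whenever }c_j\ne0.
\]
Consider
\[
c^+=(0,0,3,-1),\qquad c^-=(1,-3,0,0),\qquad c^0=-c^+-c^-.
\]
The corresponding functions $\ell_c$ are $2r-1$, $-2r-1$ and $2$. So
there are admissible pairs $(c^\pm,R^\pm)$ and $(c^0,R^0)$, where
$R^+$ takes values in $[1,2]$, $R^-$ takes values in $[-2,-1]$, and
$R^0=\rho_j$ on $I_j$ for all $j$.

We can join $(c^+,R^+)$ to $(c^0,R^0)$ through admissible pairs by
three line segments. First move $c$ to $(0,0,1,-1)$, for which
$\ell_c=1$. Then move $R$ to $R^0$, and finally move $c$ to $c^0$.
The pair $(c^-,R^-)$ is joined to $(c^0,R^0)$ in the same way,
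through $(1,-1,0,0)$. Take a smooth loop of admissible pairs that
rests at each of the three pairs for almost a third of the time. The
mean of $c$ is then as small as we like. Since $(c,R^0)$ is
admissible for all $c$ near $c^0$, a small change makes this mean
zero.

We obtain admissible pairs $(c(\theta),R(\theta,\cdot))$,
$\theta\in\T$, with $\int c=0$. Subtracting one constant from $R$ and
from all the $\rho_j$, we arrange that $\int_{\T^2}R=0$. Next multiply
$R$ and the $\rho_j$ by a small $\delta>0$, and put
\[
\xi_j=\nu-U(x,\rho_j)\,\mu.
\]
Then $\xi_j(u_{\rho_j})=0$ and $\xi_j(u_R)=R-\rho_j+O(\delta^2)$,
while $\ell_c\circ R$ is at least a positive constant times $\delta$.
We fix $\delta$ so small that, for some $\eta>0$,
\begin{equation}\label{profile}
\sum_jc_j(\theta)\,\xi_j\big(u_{R(\theta,\theta')}\big)\ge\eta
\quad\text{on }\T^2\times Y_1.
\end{equation}

\medskip

Step 2. {\it Oscillations on $Y_1$.} Given $\epsilon>0$, we construct
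\[
H'(\psi,x)=\sum_{j=1}^4\delta_j\cos(\psi+\vartheta_j(x))
\]
and functions $F_j,Q_j$ of $(\psi,x,y)$ such that
\begin{equation}\label{first}
\big|d_xQ_j+V(y,H')\,d_xF_j-\xi_j\big|<\epsilon,\qquad
\big|d_xQ_j(u_{\rho_j})\big|<\epsilon.
\end{equation}
The numbers $\delta_j>0$ are taken so small that $\partial_rV>0$ for
$|r|\le\sum\delta_j$.

Suppose that the sum $H'_{j-1}$ of the first $j-1$ terms and the
number $\delta_j$ have been chosen. Put
$p(\theta)=V(y,H'_{j-1}+\delta_j\cos\theta)$, and let $\gamma$ be the
mean of $p(\theta)\cos\theta$ over $\T$. Both depend on $(\psi,x,y)$,
and $\gamma>0$ because $V$ increases with $r$. The two functions
\[
\gamma^{-1}\cos(\psi+\theta),\qquad
1-\gamma^{-1}p(\psi+\theta)\cos(\psi+\theta)
\]
have zero mean in $\theta$. Apply Proposition \ref{osc} to this pair,
with the form $\xi_j$ on $Y_1$ and the parameters $(\psi,y)$. It gives
$\vartheta_j$ and $(F_j,Q_j)$ satisfying the first inequality of
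\eqref{first} with $H'_j$ in place of $H'$. The second inequality
holds because $d_xQ_j$ is as close as we like to a multiple of
$\xi_j$. We choose $\delta_{j+1},\dots,\delta_4$ after $F_j$, and so
small that the first inequality survives when $H'_j$ is replaced by
$H'$.

\medskip

Step 3. {\it Oscillations on $Y_2$.} Let $\beta_j:\T\to\R$ have mean
$1$ and support in $I_j$. Given $\epsilon'>0$, we apply Proposition
\ref{osc} twice on $Y_2$, with parameters $(\phi_1,\phi_2)\in\T^2$.
The first application gives $\vartheta$ and the functions $K_j$, and
the second gives $\vartheta'$ and the functions $L_j$, such that
$|K_j|,|L_j|<\epsilon'$ and, up to errors less than $\epsilon'$,
\begin{align*}
d_yK_j&=c_j(\phi_1+\vartheta(y))\,\nu',\\
d_yL_j&=c_j(\phi_1+\vartheta(y))\,
\big(1-\beta_j(\phi_2+\vartheta'(y))\big)\,\mu'.
\end{align*}
Put
\[
H=R\big(\phi_1+\vartheta(y),\,\phi_2+\vartheta'(y)\big),\qquad
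G=\sum_j(K_jF_j+L_jQ_j).
\]
The functions $F_j,Q_j$ are already fixed. So up to an error that
tends to zero with $\epsilon'$, the number $d_xd_yG(u_H,s_{H'})$
equals
\[
\sum_jc_j\big(V(y,H')\,d_xF_j+d_xQ_j\big)(u_H)
-\sum_jc_j\beta_j\,d_xQ_j(u_H).
\]
By admissibility, $H=\rho_j$ wherever $c_j\beta_j\ne0$. Hence
\eqref{first} shows that the second sum is $O(\epsilon)$. By
\eqref{first} and \eqref{profile}, the first sum is at least
$\eta-O(\epsilon)$. The constants here do not depend on Step 2.
Choosing first $\epsilon$ and then $\epsilon'$ small, we get
\eqref{pos} for all $(\phi_1,\phi_2)$.

Finally restrict to $(\phi_1,\phi_2)=(\phi,q\phi)$ with a large
integer $q$. Since $\int_{\T^2}R=0$, the mean of $H$ in $\phi$ tends
to zero uniformly in $y$ as $q\to\infty$. So we can subtract this
mean from $H$ and keep \eqref{pos}. The function $H'$ has zero mean
in $\psi$ by its definition.
\end{proof}

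Next we describe a model. Let $e_0,e_1,e_2$ be the standard basis of
$\R^3$, and put
\[
W=\R^3\otimes\R^3,\qquad \bE=W\oplus W^*\oplus\R^4 .
\]
Thus $\dim\bE=22$. Write $a_-,t_-,a_+,t_+$ for the coordinates on
$\R^4$. The symplectic form $\omega$ on $\bE$ is the sum of
$da_-\wedge dt_-+da_+\wedge dt_+$ and the canonical form on
$W\oplus W^*$, for which $\omega(w,w^*)=w^*(w)$. For $\beta\in\R^2$
and $\lambda>1$ we define three linear maps of $W$:
\begin{itemize}
\item $R_-(\beta)$ acts on the first tensor factor. It fixes $e_0$
and sends $e_i$ to $e_i+\beta_ie_0$ for $i=1,2$.
\item $R_+(\beta)$ acts on the second tensor factor. It fixes
$e_1,e_2$ and sends $e_0$ to $e_0+\beta_1e_1+\beta_2e_2$.
\item $A=\lambda\cdot\mathrm{diag}(\lambda,1,1)\otimes
\mathrm{diag}(\lambda,1,1)$.
\end{itemize}
We extend them to symplectic maps of $\bE$. On $W^*$ they act by the
inverse transpose. On $\R^4$ the maps $R_\pm(\beta)$ are the
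identity, and
$A=\mathrm{diag}(\lambda^2,\lambda^{-2},\lambda^{-2},\lambda^2)$.
Then $R_-$ and $R_+$ are commuting representations of $\R^2$, and
\begin{equation}\label{conj}
AR_-(\beta)A^{-1}=R_-(\lambda\beta),\qquad
A^{-1}R_+(\beta)A=R_+(\lambda\beta).
\end{equation}
Let $u=e_0\otimes e_0\in W$ and $s=e_0^*\otimes e_0^*\in W^*$. These
are eigenvectors of $A$ with eigenvalues $\lambda^3$ and
$\lambda^{-3}$, and the other eigenvalues lie in
$[\lambda^{-2},\lambda^2]$. Hence
\begin{equation}\label{rankone}
\begin{aligned}
\lambda^{-3}A&=u\otimes\omega(\cdot,s)+O(\lambda^{-1}),\\
\lambda^{-3}A^{-1}&=-s\otimes\omega(\cdot,u)+O(\lambda^{-1}).
\end{aligned}
\end{equation}

Fix $m$, and let $\cS$ be the product of $22$ copies of $S_m$, one
for each linear coordinate of $\bE$. The group $\bE$ acts locally
freely on $\cS$ by $\zeta\cdot(w_k)=(e^{i\zeta_k}w_k)$. So a map
$\cS\to\bE$ can be regarded as a vector field on $\cS$. We write
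$\ba_\pm,\bt_\pm:\cS\to S_m$ for the components that correspond to
$a_\pm,t_\pm$.

Fix a map $b:S_m\to\R^2$ whose derivative along the Hopf flow never
vanishes. It is given by Proposition \ref{osc}, with
$P=(\cos\theta,\sin\theta)$ and a form $\xi$ equal to $1$ on the Hopf
field. Define two vector fields on $\cS$ by
\begin{align*}
v_+&=R_+(b(\ba_+))\,u
=e_0\otimes\big(e_0+b_1(\ba_+)e_1+b_2(\ba_+)e_2\big),\\
v_-&=R_-(b(\ba_-))\,s
=\big(e_0^*-b_1(\ba_-)e_1^*-b_2(\ba_-)e_2^*\big)\otimes e_0^*.
\end{align*}
The field $v_\pm$ takes values in $W\oplus W^*$, and it is everywhere
independent of its derivative along $\partial_{a_\pm}$.

The orbits of $\bE^2=\bE\oplus\bE$ on $\cS^2=\cS\times\cS$ are
symplectic. So a function on $\cS^2$ has a Hamiltonian vector field
tangent to the orbits. We call the time-one map $h$ of a
time-dependent field of this kind {\it Hamiltonian}, and we write
$Dh(z)\in\mathrm{Sp}(\bE^2)$ for its derivative along the orbit of
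$z$.

\begin{pro}\label{connect}
Let $v,v'\in\{v_-,v_+\}$, and consider the fields $p(x,y)=(v(x),0)$
and $q(x,y)=(0,v'(y))$ on $\cS^2$. There is a Hamiltonian map $h$ of
$\cS^2$ such that
\[
\omega\big(Dh(z)\,p(z),\,q(hz)\big)>0\quad\text{for all }z\in\cS^2.
\]
\end{pro}

\begin{proof}
Write $a,t,\bt$ for the objects that have the same sign as $v$, and
$a',t',\bt'$ for those that have the same sign as $v'$. The families
\[
u_r(x)=v\big((-r\partial_a)\cdot x\big),\qquad
s_r(y)=v'\big((-r\partial_{a'})\cdot y\big)
\]
satisfy the hypothesis of Proposition \ref{ineq}. Let $H,H',G$ be the
functions it provides.

Since $H$ has zero mean in $\phi$, Proposition \ref{osc} gives
$\vartheta:S_m\to\T$ and a function $\Psi$ on $S_m\times\cS$ with
\[
|\partial_t\Psi(w,y)-H(\vartheta(w),y)|<\epsilon,\qquad
|d_y\Psi|<\epsilon.
\]
Here $\partial_t$ is the derivative in $w$ along the Hopf flow. Let
$B$ be the time-one map of the Hamiltonian $\Psi(\bt(x),y)$. Its flow
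moves $x$ along $\partial_a$ with speed $\partial_t\Psi$, and so
preserves $\bt(x)$. It moves $y$ with speed $O(\epsilon)$. Therefore
\[
B(x,y)=\big((r\partial_a)\cdot x,\,\tilde y\big),\qquad
r=H(\vartheta(\bt(x)),\tilde y)+O(\epsilon),
\]
where $r$ and $\tilde y$ depend only on $\bt(x)$ and $y$. As
$dt(v)=0$, the matrix $DB$ fixes the vector $p$. So the field
$\tilde p=B_*p$ has the form
\[
\tilde p(x,y)=(u_r(x),0),\qquad r=H(\vartheta(\bt(x)),y)+O(\epsilon).
\]
In the same way we find $\vartheta'$ and a Hamiltonian map $B'$ such
that $\tilde q=B'_*q$ has the form
\[
\tilde q(x,y)=(0,s_{r'}(y)),\qquad
r'=H'(\vartheta'(\bt'(y)),x)+O(\epsilon).
\]

Put $\Gamma(x,y)=G(\vartheta(\bt(x)),\vartheta'(\bt'(y)),x,y)$. The
fields $u_r$ do not move $\bt$, and the fields $s_r$ do not move
$\bt'$. Hence
$d_xd_y\Gamma(\tilde p,\tilde q)=d_xd_yG(u_r,s_{r'})$, which is
everywhere positive for small $\epsilon$ by \eqref{pos}. Fix such an
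$\epsilon$, and let $\varphi_\kappa$ be the Hamiltonian flow of
$\Gamma$. The fields $\tilde p$ and $\tilde q$ take values in
$\omega$-orthogonal summands of $\bE^2$. It follows that
\[
\omega\big(D\varphi_\kappa(z)\,\tilde p(z),\,\tilde q(\varphi_\kappa z)\big)
=\kappa\,d_xd_y\Gamma(\tilde p,\tilde q)(z)+O(\kappa^2).
\]
This is positive for small $\kappa>0$, and we take
$h=(B')^{-1}\circ\varphi_\kappa\circ B$.
\end{proof}

\section{dominated splitting and Hamiltonian isotopy}

We now carry the model over to the manifold. Let $M$, $e$ and $g$ be
as in the Main Theorem, and let
\[
\hat M=M\times[0,1]\,/\,(x,1)\sim(gx,0)
\]
be the mapping torus, with fibers $M_\tau=M\times\{\tau\}$. Let
$\mathcal{T}$ be the bundle tangent to the fibers. Since $g_*e$ is
homotopic to $e$, there is a symplectic splitting
$\mathcal{T}=\bE\oplus\bE\oplus\bF$ in which the first two summands
are trivial. Let $\pi^1,\pi^2,\pi^0$ be the three projections,
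extended by zero on $\partial_\tau$. We give $\bF$ a metric and
identify its nearby fibers by parallel transport. In the model we
take $m=3m_0$, where $m_0=\dim\hat M+1$.

The construction has two large parameters $\lambda$ and $N$, and $N$
is chosen after $\lambda$. We write $o(1)$ for a quantity whose
supremum over $\hat M$ satisfies
$\lim_{\lambda\to\infty}\limsup_{N\to\infty}=0$.

For $\pi=\pi^1$ or $\pi^2$, we define two maps
$\Theta_\pm:\hat M\to\cS$ and two $\bE$-valued $1$-forms $\xi_\pm$.
Let $\ba_-(\Theta_-)$ be a phase for $a_-\circ\pi$, and let
$\ba_+(\Theta_+)$ be a phase for $a_+\circ A\pi$, as in Proposition
\ref{phase}. Put
\[
b_\pm=b(\ba_\pm(\Theta_\pm)),\qquad
\xi_-=R_+(-\lambda b_+)\,\pi,\qquad
\xi_+=R_-(-\lambda b_-)\,A\pi .
\]
By \eqref{conj} we have $\xi_+=T\xi_-$, where
$T=R_+(b_+)\,A\,R_-(b_-)^{-1}$. As $b$ is bounded, \eqref{rankone}
gives
\begin{equation}\label{switch}
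\begin{aligned}
\lambda^{-3}T&=v_+(\Theta_+)\otimes\omega(\cdot,v_-(\Theta_-))+o(1),\\
\lambda^{-3}T^{-1}&=-v_-(\Theta_-)\otimes\omega(\cdot,v_+(\Theta_+))+o(1).
\end{aligned}
\end{equation}

The remaining components of $\Theta_\pm$ should be phases for the
coordinates of $\xi_\pm$. These forms depend on $N$, so we patch
together phases of fixed forms. Choose periodic functions
$\chi_1,\chi_2,\chi_3$ on $\R^2$ with $\sum\chi_i^2=1$, such that the
support of each is a disjoint union of translates of a compact disk.
They come from a hexagonal tiling with three colors. For each
component $C$ of the support of $\beta\mapsto\chi_i(\lambda^{1/2}\beta)$,
pick a point $\beta_C\in C$.

Let $\ell\ne a_-$ be a coordinate of $\bE$. Let
$\Theta^C:\hat M\to S_{m_0}$ be a phase for
$\ell\circ R_+(-\beta_C)\pi$. The component of $\Theta_-$ that
corresponds to $\ell$ is defined to be
\[
\big(\chi_i(\lambda^{3/2}b_+)\,\Theta^{C_i}\big)_{i=1,2,3}\in S_m,
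\]
where $C_i$ is the component for $\chi_i$ that contains $\lambda b_+$.
The $i$-th entry is zero if there is no such component. For a given
$\lambda$ only finitely many components occur. The components of
$\Theta_+$ with $\ell\ne a_+$ are defined in the same way, using
$b_-$ and the forms $\ell\circ R_-(-\beta_C)A\pi$.

We mark by a superscript $1$ or $2$ the objects built from $\pi^1$ or
$\pi^2$. For a pair of signs $\sigma=(\sigma_1,\sigma_2)$ put
\begin{align*}
\Theta_\sigma&=(\Theta^1_{\sigma_1},\Theta^2_{\sigma_2}):\hat M\to\cS^2,\\
\Xi_\sigma&=(\xi^1_{\sigma_1},\xi^2_{\sigma_2},\pi^0):
\mathcal{T}\to\bE^2\oplus\bF .
\end{align*}
The map $\Xi_\sigma$ is a symplectic isomorphism of bundles.

\begin{pro}\label{transplant}
Let $h$ be the Hamiltonian map of $\cS^2$ generated by $K_t$. Let
$\tilde h:\hat M\to\hat M$ be the map generated on each fiber
$M_\tau$ by the Hamiltonian $N^{-2}K_t\circ\Theta_\sigma$. Then
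\begin{align*}
\Theta_\sigma(\tilde hx)&=h(\Theta_\sigma x)+o(1),\\
\Xi_\sigma(\tilde hx)\,D\tilde h(x)\,\Xi_\sigma(x)^{-1}
&=Dh(\Theta_\sigma x)\oplus\Id_{\bF}+o(1).
\end{align*}
For each large fixed $\lambda$, we have $d(x,\tilde hx)=O(1/N)$.
\end{pro}

\begin{proof}
Fix a finite Darboux atlas of $M$. In a chart that contains $x$ well
inside, parametrize the fiber of $x$ by
\[
\iota(\zeta)=x+N^{-1}\Xi_\sigma(x)^{-1}\zeta,\qquad
\zeta\in\bE^2\oplus\bF_x .
\]
Let $\bF_x$ act trivially on $\cS^2$. We claim that for $\zeta$ in a
bounded set
\begin{equation}\label{flat}
\Theta_\sigma(\iota(\zeta))=\zeta\cdot\Theta_\sigma(x)+o(1),\qquad
\Xi_\sigma(\iota(\zeta))\,\Xi_\sigma(x)^{-1}=\Id+o(1),
\end{equation}
and that the first estimate holds with all derivatives in $\zeta$.

The two factors can be treated separately, and we write $\zeta$ also
for the component in the factor under consideration. Suppose that its
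sign is $-$, and let $N\to\infty$ with $\lambda$ fixed. Since
$a_-\circ\xi_-=a_-\circ\pi$, the claim for the component
$\ba_-(\Theta_-)$ is \eqref{ph}. Since
$a_+\circ A\pi=\lambda^{-2}a_+\circ\xi_-$, \eqref{ph} also shows that
$\ba_+(\Theta_+)\circ\iota$ is asymptotic to its value at $\zeta=0$
multiplied by $e^{i\lambda^{-2}a_+(\zeta)}$. So in the limit all
derivatives of $\lambda^{3/2}b_+\circ\iota$ of positive order are
$O(\lambda^{-1/2})$.

This has two consequences. First,
$R_+(\lambda b_+(x)-\lambda b_+(\iota\zeta))=\Id+o(1)$, which gives
the second estimate of \eqref{flat}. Second, the functions
$\chi_i(\lambda^{3/2}b_+\circ\iota)$ are constant up to $o(1)$, with
all derivatives. For each $i$ at most one component $C$ is then
involved, and $|\lambda b_+(x)-\beta_C|=O(\lambda^{-1/2})$. By
\eqref{ph}, $\Theta^C\circ\iota$ is asymptotic to $\Theta^C(x)$
multiplied by
\[
\exp\big(i\,\ell(R_+(\lambda b_+(x)-\beta_C)\zeta)\big)
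=e^{i\ell(\zeta)}+o(1).
\]
This gives the first estimate. For the sign $+$ the argument is the
same, using $a_+\circ\xi_+=a_+\circ A\pi$ and
$a_-\circ\pi=\lambda^{-2}a_-\circ\xi_+$.

Now $\iota^*\omega$ is $N^{-2}$ times the linear symplectic form. So
in the coordinate $\zeta$ the map $\tilde h$ is generated by
$K_t\circ\Theta_\sigma\circ\iota$ with respect to the linear form. By
\eqref{flat} this function is $o(1)$-close, with all derivatives on
bounded sets, to $K_t(\zeta\cdot\Theta_\sigma(x))$. The latter has
uniformly bounded derivatives. It generates the lift of $h$ to
$\bE^2$, times the identity of $\bF_x$. Hence
$\iota^{-1}(\tilde hx)$ is bounded, and the two time-one maps have
$o(1)$-close values and derivatives at $0$. The proposition follows
from this and \eqref{flat}.
\end{proof}

\vskip.4cm

\noindent{\it Proof of Main Theorem.} We go around the cycle
\[
\sigma^0=(-,-),\quad\sigma^1=(+,-),\quad\sigma^2=(+,+),\quad
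\sigma^3=(-,+),
\]
with indices modulo $4$, and write $\Theta_j,\Xi_j$ for
$\Theta_{\sigma^j},\Xi_{\sigma^j}$. Each step changes the sign of one
factor. By \eqref{switch},
\begin{equation}\label{step}
\lambda^{-3}\,\Xi_{j+1}\Xi_j^{-1}
=\pm\,p_{j+1}(\Theta_{j+1})\otimes\omega(\cdot,q_j(\Theta_j))+o(1),
\end{equation}
where $q_j$ and $p_{j+1}$ are fields on $\cS^2$, each equal to $v_-$
or $v_+$ in the factor whose sign changes. The two factors change
alternately, so $p_j$ and $q_j$ belong to different factors.
Proposition \ref{connect}, with the factors exchanged if necessary,
gives Hamiltonian maps $h_j$ of $\cS^2$ and a constant $c>0$ with
\begin{equation}\label{trans}
\omega(Dh_j\,p_j,\,q_j\circ h_j)\ge c\qquad(j=0,1,2,3).
\end{equation}
These do not depend on $\lambda$ or $N$. Let $\tilde h_j$ be the map
of $\hat M$ associated with $h_j$ and $\sigma^j$ by Proposition
\ref{transplant}.

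Every phase we used belongs to a form that vanishes on
$\partial_\tau$. So for fixed $\lambda$ we have
$N^{-1}\sup|\partial_\tau\Theta_j|\to0$ for all $j$. Hence there are
integers $J=J(\lambda,N)$ such that, as $N\to\infty$,
\[
J\to\infty,\qquad J/N\to0,\qquad J^{-1}\sup|\partial_\tau\Theta_j|\to0.
\]
Let $\Sigma$ be the time-$1/J$ map of $\partial_\tau$. It changes
each $\Theta_j$, and therefore each $b_\pm$, by an amount that tends
to zero as $N\to\infty$. So its derivative on $\mathcal{T}$, read
through $\Xi_0$, is $\Id+o(1)$. Define
\[
\Phi=\Sigma\circ\tilde h_3\circ\tilde h_2\circ\tilde h_1\circ\tilde h_0 .
\]

To compute $D\Phi$ on $\mathcal{T}$, read $D\tilde h_j$ through
$\Xi_j$ and insert the four changes of frame \eqref{step}. Write
\[
p(x)=p_0(\Theta_0x),\qquad
\alpha_x=\omega\big(Dh_0(\Theta_0x)\,\cdot\,,\,q_0(h_0\Theta_0x)\big),
\]
where $\alpha_x$ is extended by zero on $\bF$. Proposition
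\ref{transplant} gives
\begin{equation}\label{final}
\lambda^{-12}\,\Xi_0(\Phi x)\,D\Phi(x)\,\Xi_0(x)^{-1}
=\gamma(x)\,p(\Phi x)\otimes\alpha_x+o(1).
\end{equation}
Up to sign, $\gamma(x)$ is a product of values of the three functions
in \eqref{trans} with $j=1,2,3$. Thus $|\gamma|\ge c^3$, and
$\alpha_x(p(x))\ge c$ by the case $j=0$. Moreover $|p|\ge1$, and
$\gamma,p,\alpha$ are bounded independently of $\lambda$ and $N$.

Measure vectors of $\mathcal{T}$ through $\Xi_0$. Let
$\mathcal{C}(x)$ be the closed cone of a small fixed angle around the
line $\R p(x)$. We choose the angle, independently of $\lambda$ and
$N$, so that $|\alpha_x|$ has a uniform positive lower bound on the
unit vectors of $\mathcal{C}(x)$. Fix a large $\lambda$. By
\eqref{final}, for all large $N$ the map $D\Phi$ sends
$\mathcal{C}(x)\setminus\{0\}$ into the interior of
$\mathcal{C}(\Phi x)$, and at least doubles the length of its
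vectors.

The map $f=\Phi^J|_{M_0}$ is a symplectomorphism of $M$ with the same
two properties. By the cone criterion (see \cite[Appendix B]{BDV}) it
has a dominated splitting $E^{cs}\oplus E^u$, where $E^u$ is a
uniformly expanded line field. Let $E^s$ and $E^{cu}$ be the
$\omega$-orthogonal complements of $E^{cs}$ and $E^u$ respectively.
The invariant form $\omega$ identifies $E^s$ with the dual of $E^u$,
and $E^{cu}$ with the dual of $E^{cs}$. So $E^s$ is uniformly
contracted and $E^s\oplus E^{cu}$ is dominated. Hence $f$ is
partially hyperbolic, with $E^c=E^{cs}\cap E^{cu}$.

Finally $f=g\circ h$, where $h$ is the composition of the $4J$
restrictions of the maps $\tilde h_j$ to the fibers $M_{k/J}$,
$0\le k<J$. Each of these is a Hamiltonian diffeomorphism of $M$ that
moves points by $O(1/N)$ and has Hofer norm $O(1/N^2)$. Since
$J/N\to0$, both $d_{C^0}(h,\mathrm{id})$ and the Hofer norm of $h$
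are less than $\epsilon$ for large $N$. \qed

\vskip.4cm

\noindent{\it Proof of Corollary \ref{cor}.} The set $\mathcal{U}_0$
of partially hyperbolic maps in $\Ham(M)$ is $C^1$ open, and by the
Main Theorem it is dense in both senses. Every periodic point of such
a map has an eigenvalue of modulus greater than one along $E^u$. The
entropy of volume is positive by Pesin's formula. This proves (1),
and we take $\mathcal{U}=\mathcal{U}_0$ if $H^1(M;\R)\ne0$.

If $H^1(M;\R)=0$, a smooth symplectomorphism that is $C^1$ close to a
Hamiltonian one is Hamiltonian. Dolgopyat and Wilkinson \cite{DW}
proved that the stably accessible maps form a $C^1$ open and dense
subset of the partially hyperbolic symplectomorphisms. Let
$\mathcal{U}$ be the set of stably accessible maps in
$\mathcal{U}_0$. It is still dense in both senses, since a $C^1$
small Hamiltonian diffeomorphism has small Hofer norm. An accessible
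partially hyperbolic map that preserves volume is transitive, by a
theorem of Brin \cite{B}. Avila, Bochi and Wilkinson \cite{ABW}
proved that the $C^1$ generic partially hyperbolic symplectomorphism
is ergodic. This proves (2). \qed

\begin{remark}
Some condition on $M$ is needed in the Main Theorem, since the line
field $E^u$ forces $\chi(M)=0$. The number $44$ comes from the model
and is surely not optimal. We do not know whether $\chi(M)=0$ is
sufficient in high dimensions, nor whether a Hamiltonian
diffeomorphism of $\T^4$ can be partially hyperbolic. The proof also
applies the maps $\tilde h_j$ in a fixed cyclic order. So it does not
cover Hamiltonian flows without a global cross section, such as those
on star-shaped energy surfaces in $\R^{2n}$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ABW} A. Avila, J. Bochi and A. Wilkinson, {\it Nonuniform
center bunching and the genericity of ergodicity among $C^1$
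partially hyperbolic symplectomorphisms}, Ann. Sci. \'Ec. Norm.
Sup\'er. {\bf 42} (2009), 931--979.

\bibitem{BV} J. Bochi and M. Viana, {\it Lyapunov exponents: how
frequently are dynamical systems hyperbolic?}, in Modern dynamical
systems and applications, Cambridge Univ. Press, 2004, 271--297.

\bibitem{BDV} C. Bonatti, L. J. D\'iaz and M. Viana, {\it Dynamics
beyond uniform hyperbolicity}, Springer, 2005.

\bibitem{BGHP} C. Bonatti, A. Gogolev, A. Hammerlindl and R. Potrie,
{\it Anomalous partially hyperbolic diffeomorphisms III: abundance
and incoherence}, Geom. Topol. {\bf 24} (2020), 1751--1790.

\bibitem{B} M. Brin, {\it Topological transitivity of one class of
dynamic systems and flows of frames on manifolds of negative
curvature}, Funct. Anal. Appl. {\bf 9} (1975), 8--16.

\bibitem{BI} D. Burago and S. Ivanov, {\it Partially hyperbolic
diffeomorphisms of $3$-manifolds with abelian fundamental groups},
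J. Mod. Dyn. {\bf 2} (2008), 541--580.

\bibitem{DW} D. Dolgopyat and A. Wilkinson, {\it Stable
accessibility is $C^1$ dense}, Ast\'erisque {\bf 287} (2003), 33--60.

\bibitem{GOR} A. Gogolev, P. Ontaneda and F. Rodriguez Hertz, {\it
New partially hyperbolic dynamical systems I}, Acta Math. {\bf 215}
(2015), 363--393.

\bibitem{G} M. Gromov, {\it Partial differential relations},
Springer, 1986.

\bibitem{HT} V. Horita and A. Tahzibi, {\it Partial hyperbolicity
for symplectic diffeomorphisms}, Ann. Inst. H. Poincar\'e Anal. Non
Lin\'eaire {\bf 23} (2006), 641--661.

\bibitem{SX} R. Saghin and Z. Xia, {\it Partial hyperbolicity or
dense elliptic periodic points for $C^1$-generic symplectic
diffeomorphisms}, Trans. Amer. Math. Soc. {\bf 358} (2006),
5119--5138.

\bibitem{W} A. Wilkinson, {\it Stable ergodicity of the time-one map
of a geodesic flow}, Ergodic Theory Dynam. Systems {\bf 18} (1998),
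1545--1587.

\bibitem{Z} P. Zhang, {\it A diffeomorphism with global dominated
splitting can not be minimal}, arXiv:1011.2844.

\end{thebibliography}

\end{document}
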